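\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\newcommand{\FP}{\mathbf P}
\newcommand{\CL}{\mathcal L}
\newcommand{\CK}{\mathcal K}
\newcommand{\CS}{\mathcal S}
\newcommand{\CE}{\mathcal E}
\newcommand{\CD}{\mathcal D}
\newcommand{\CO}{\mathcal O}
\newcommand{\CX}{\mathcal X}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|_\eps}

\begin{document}

\title{A non-Newtonian hydrodynamic limit of the thermostated Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive a non-Newtonian fluid equation from the Boltzmann equation with a local, momentum conserving thermostat. Maxwell molecules and hard potentials with angular cutoff are covered, including hard spheres. We study planar flows whose shear rate is a small but fixed fraction of the collision frequency, so that the Mach number is of the order of the inverse Knudsen number. As the Knudsen number vanishes, the solution converges to a field of non-Maxwellian steady shear states, with an explicit rate and for all times on the viscous scale. The limiting velocity solves a quasilinear parabolic equation with a shear dependent viscosity. For Maxwell molecules the stress obeys the cubic law of a Rabinowitsch fluid.
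\end{abstract}

\maketitle

\section{Introduction}

The stress in a sheared gas is proportional to the shear rate only when that rate is negligible compared with the collision frequency. This has been known since Galkin \cite{Gal} and Truesdell \cite{Tru} solved the moment equations of uniform shear flow for Maxwell molecules. If a thermostat removes the viscous heat, the flow reaches a non-Maxwellian steady state. Duan and Liu \cite{DL} constructed such states for Maxwell molecules and hard potentials under small deformation. These states define a non-Newtonian stress law. They are spatially homogeneous, however, and do not show that the law governs any flow in which the shear rate varies. In this paper we prove that it does: in a suitable hydrodynamic limit, the steady shear states take the place of the local Maxwellians.

We consider a distribution $F(t,y,v)$, with $y\in\R$ and $v\in\R^3$, solving
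\begin{equation}\label{BE}
\eps^2\pa_tF+\eps v_2\pa_yF-\nabla_v\cdot\big(\beta(v-u)F\big)=Q(F,F),\qquad \beta=\kappa\rho(T-1).
\end{equation}
Here $\eps\in(0,1]$ is the Knudsen number, $\kappa>0$ is fixed, and
\[
\rho=\int F\,dv,\quad \rho u=\int vF\,dv,\quad \mathsf P=\int(v-u)\otimes(v-u)F\,dv,\quad 3\rho T=\operatorname{tr}\mathsf P .
\]
The friction is a local version of the thermostat of Berendsen et al.\ \cite{Ber}. It acts on the velocity relative to the local mean, as in the profile unbiased thermostats of \cite{EM}, and so conserves mass and momentum. The collision operator is
\[
Q(f,g)=Q^+(f,g)-Q^-(f,g)=\int_{\R^3}\int_{\mathbb S^2}|v-v_*|^\gamma B_0(\cos\phi)\,[f(v_*')g(v')-f(v_*)g(v)]\,d\omega\,dv_*,
\]
where $v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\omega$ and $\phi$ is the angle between $\omega$ and $v-v_*$. We assume
\begin{equation}\label{ker}
0\le\gamma\le1,\qquad 0<B_0\le C\quad\text{a.e.},
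\end{equation}
which is Grad's cutoff in this parametrization. We impose the Lees--Edwards condition \cite{LE} with mean shear $\bar a\in\R$, and normalize the mass:
\begin{equation}\label{LEc}
F(t,y+1,v+\eps^{-1}\bar ae_1)=F(t,y,v),\qquad \int_0^1\rho\,dy=1 .
\end{equation}
The case $\bar a=0$ is the periodic one. We are interested in flows with $u_1$ of size $1/\eps$. Then the ratio $\eps\pa_yu_1/\rho$ of the shear rate to the collision frequency, the Weissenberg number, does not vanish with $\eps$.

For constants $\rho$ and $a$, the function $\rho G_a(v-\eps^{-1}a\rho ye_1)$ solves \eqref{BE} if
\begin{equation}\label{st}
-\beta_a\nabla\cdot(wG_a)-aw_2\pa_{w_1}G_a=Q(G_a,G_a),\qquad\int[1,w]G_a\,dw=[1,0],\qquad\beta_a=\kappa(T_a-1),
\end{equation}
where $T_a=\frac13\int|w|^2G_a\,dw$. Up to a dilation of $w$, this is the steady problem of \cite{DL} for simple shear. Put
\[
P(a)=\int w\otimes w\,G_a\,dw,\qquad\theta(a)=P_{22}(a),\qquad\Sigma(a)=-P_{12}(a)/P_{22}(a).
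\]
Let $\mu=(2\pi)^{-3/2}e^{-|w|^2/2}$, and let $H^n_\ell$ be the space of functions whose derivatives up to order $n$, multiplied by $\lag w\rag^\ell=(1+|w|^2)^{\ell/2}$, belong to $L^2(\R^3)$. Our first statement collects what we need about \eqref{st}.

\begin{theorem}\label{th1}
Assume \eqref{ker}. For every integer $N\ge10$ there is $a_*>0$ such that \eqref{st} has a solution $G_a\ge0$ for $|a|\le a_*$, with $G_0=\mu$, and $a\mapsto G_a$ is of class $C^N$ with values in $H^N_N$. It is the only solution in a fixed neighborhood of $\mu$ in a weighted $H^1$ space. There are constants $\eta>0$, $\Psi>0$ and $\eta_3\in\R$, depending only on the collision kernel, such that
\begin{equation}\label{expn}
\Sigma(a)=\eta a+\Big(\eta_3-\frac{\gamma\eta^2}{6\kappa}\Big)a^3+O(a^5),\qquad P_{11}(a)-P_{22}(a)=\Psi a^2+O(a^4).
\end{equation}
If $\gamma=0$ and $\nu_0=\frac34\int_{\mathbb S^2}B_0\sin^2\phi\,d\omega$, then
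\begin{equation}\label{cubic}
\nu_0\Big(\Sigma+\frac23\Sigma^3\Big)=a,\qquad\theta=\frac{1+\nu_0\Sigma^2/(3\kappa)}{1+2\Sigma^2/3}.
\end{equation}
\end{theorem}

The existence of these states is essentially that of \cite{DL}, and \eqref{cubic} is a form of the classical solution of the moment equations, see \cite{GS}. We include a proof because we need the dependence on $a$. By \eqref{expn} the normal stresses differ, for every kernel and every $\kappa$. The function $\Sigma$ is nonlinear for all but at most one value of $\kappa$, and it is shear thinning if $\gamma=0$ or if $\kappa$ is small.

The limit equation is simplest in a mass coordinate $x\in\T=\R/\mathbb Z$. It reads
\begin{equation}\label{lim}
\pa_tU=p(t)\,\pa_x\Sigma(a),\qquad a=\pa_xU,\qquad p(t)=\int_\T\theta(a)\,dx,\qquad U(t,x+1)=U(t,x)+\bar a .
\end{equation}
The limiting density $\varrho$ and transverse velocity $V$ are given by
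\begin{equation}\label{rV}
\varrho=p(t)/\theta(a),\qquad\pa_xV=\pa_t(1/\varrho),\qquad\int_\T V\,dx=0 .
\end{equation}
In the Eulerian variable, defined by $dy=\varrho^{-1}dx+Vdt$, this is the system
\begin{equation}\label{eul}
\pa_t\varrho+\pa_y(\varrho V)=0,\qquad\varrho(\pa_tU+V\pa_yU)=p(t)\,\pa_y\Sigma\Big(\frac{\pa_yU}{\varrho}\Big),\qquad\varrho\,\theta\Big(\frac{\pa_yU}{\varrho}\Big)=p(t).
\end{equation}
It describes a generalized Newtonian fluid under a spatially uniform normal stress. For Maxwell molecules, \eqref{cubic} makes the shear rate a cubic polynomial of the stress, which is Rabinowitsch's law.

To compare \eqref{BE} with \eqref{lim}, we use the mass coordinate of the gas, defined by $\pa_yx=\rho$, $\eps\pa_tx=-\rho u_2$ and $x(0,0)=0$. We write
\begin{equation}\label{defH}
F(t,y,v)=H\big(t,x,v-\eps^{-1}U(t,x)e_1\big).
\end{equation}
Then \eqref{LEc} says that $H$ is $1$-periodic in $x$ and that $\int_\T\rho^{-1}dx=1$. For $\alpha=(\alpha_0,\alpha_1,\alpha_2,\alpha_3)$ set $k_\alpha=k-2\alpha_0-\alpha_1-2\alpha_2-\alpha_3$ and
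\[
\tn{h}^2=\sum_{|\alpha|\le2}\big\|\lag w\rag^{k_\alpha}(\eps\pa_x)^{\alpha_0}\pa_{w_1}^{\alpha_1}\pa_{w_2}^{\alpha_2}\pa_{w_3}^{\alpha_3}h\big\|^2_{L^2(\T\times\R^3)} .
\]
The main result of the paper is the following.

\begin{theorem}\label{th2}
Assume \eqref{ker} and let $\kappa>0$. There is $k_0$ such that for each integer $k\ge k_0$ there are $\delta_0,\lambda,C>0$, independent of $\eps$, with the following property. Let $0<\delta\le\delta_0$, and let $U_0$ satisfy $U_0(x+1)=U_0(x)+\bar a$ and
\[
\|a_0\|_{H^8(\T)}\le\delta,\qquad a_0=\pa_xU_0 .
\]
Then \eqref{lim} has a unique global solution $U$ with $U(0)=U_0$. Let $0<\eps\le1$, and let $F_0$ satisfy \eqref{LEc} and, in the variables \eqref{defH},
\begin{equation}\label{data}
\tn{H_0-\varrho(0)G_{a_0}}\le\delta\eps,\qquad\int_\T(u-\eps^{-1}U_0e_1)\big|_{t=0}\,dx=0 .
\end{equation}
Then \eqref{BE}, \eqref{LEc} has a unique global solution with datum $F_0$ for which $H$ is continuous in time in the norm $\tn{\cdot}$. It is nonnegative if $F_0$ is, and for all $t\ge0$
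\begin{equation}\label{main}
\tn{H(t)-\varrho(t)G_{a(t)}}\le C\delta\eps e^{-\lambda t}.
\end{equation}
In particular, with norms in $L^2(\T_x)$,
\begin{equation}\label{cons}
\|\eps u_1-U\|\le C\delta\eps^2e^{-\lambda t},\qquad\|\rho-\varrho\|+\Big\|\mathsf P-\rho P\Big(\frac{\eps\pa_yu_1}{\rho}\Big)\Big\|\le C\delta\eps e^{-\lambda t}.
\end{equation}
In the Eulerian variable, $(\rho,\eps u_1)$ converges to the solution $(\varrho,U)$ of \eqref{eul} with an error at most $C\delta\eps$ in $L^\infty(0,\infty;L^2(0,1))$.
\end{theorem}

Since $\delta_0$ does not depend on $\eps$, the non-Newtonian terms in \eqref{expn} survive in the limit. The datum $H_0=\varrho(0)G_{a_0}$ is admissible, and so are perturbations of it containing sound waves of amplitude $O(\delta\eps)$. For constant $a_0$, the theorem gives the stability of uniform shear flow under planar perturbations in a box of $1/\eps$ mean free paths. The result is limited to planar flows and to small, though fixed, Weissenberg numbers. We make no claim about strong shear.

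We now describe related work. James, Nota and Vel\'azquez \cite{JNV} and Bobylev, Nota and Vel\'azquez \cite{BNV} studied self-similar homoenergetic solutions for Maxwell molecules, and Duan and Liu \cite{DL21} obtained regular profiles for uniform shear. Hard potentials are treated in \cite{Kep,DLh}. Stability under spatially inhomogeneous perturbations was proved at fixed Knudsen number and for a prescribed uniform deformation, see \cite{DL21,DL,DLS} and, for dilatations, \cite{LPZ}.

The hydrodynamic limits of the elastic Boltzmann equation known to us have Maxwellian local states and lead to inviscid or Newtonian fluids, see for instance \cite{DEL,GSR,Guo}. This includes the shear flows of Esposito, Lebowitz and Marra \cite{ELM} and of Duan, Liu, Strain and Yang \cite{DLSY}, where the Weissenberg number vanishes with $\eps$. For rod suspensions, non-Newtonian corrections have been derived from the Doi model as expansions in a small Weissenberg number \cite{DEGH}.

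For gases, the idea of expanding about a local shear state comes from the physics literature, where it was developed formally by Lee and Dufty \cite{LD} and Lutsko \cite{Lut}. Pahlani, Schwartzentruber and James \cite{PSJ} calibrate constitutive laws for high rates on homogeneous flows. As far as we know, Theorem \ref{th2} is the first rigorous limit of this type for the Boltzmann equation.

The proof has to last $\eps^{-2}$ collision times, and no entropy is available relative to $G_a$. There are three main points. First, the shear stress $-p\Sigma(a)$ depends on the normal stress. Sound waves therefore force the streamwise velocity, at a rate which is $1/\eps$ on the viscous time scale. We remove this forcing exactly, by adding to the velocity the term $\pa_m(\Sigma\xi)$, where $m=x/\eps$ and $\xi$ is a suitably normalized primitive of the transverse velocity.

Second, the friction depends on $y$, and we can only work with polynomial velocity weights. Differentiating the equation in $y$ then loses a weight, which Maxwellian collisions do not restore. The derivative $\rho\pa_m-\beta\pa_{w_2}$, together with the anisotropic weights $k_\alpha$, avoids this loss.

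Third, we estimate the derivatives of the remainder modulo finitely many velocity moments. We control these by a compensating operator in the spirit of Kawashima \cite{Kaw}, which is an energy form of velocity averaging \cite{GLPS}. The $H$-theorem is then needed only for the undifferentiated remainder. There we use Caflisch's decomposition \cite{Caf}, as in \cite{AEP,DL,GMM}. Our splitting of the solution is modeled on the macro--micro decomposition of \cite{LYY}.

Section \ref{s2} treats the steady states and the limit equation, and Section \ref{s3} the time dependent problem. The collision estimates and the compensating operator are in Section \ref{s4}.

\medskip
\noindent{\it Notations.} We write $\pa_i=\pa_{w_i}$. The pairing of $L^2(\R^3)$ is $\lag\cdot,\cdot\rag$. The inner products with weights $\lag w\rag^{2\ell}$ and $\mu^{-1}$ are $\lag\cdot,\cdot\rag_\ell$ and $\lag\cdot,\cdot\rag_\mu$, with norms $|\cdot|_\ell$ and $|\cdot|_\mu$. Double bars include an $L^2$ integration in space. The letters $C$ and $\lambda$ denote positive constants, independent of $\eps$ and $\delta$, which may change from line to line.

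\section{Steady problem}\label{s2}

Set $\FP f=(\lag f,1\rag+w\cdot\lag f,w\rag)\mu$ and $e(f)=\frac13\lag f,|w|^2-3\rag$. Let
\[
Lf=Q(\mu,f)+Q(f,\mu)=\CK f-\nu f,\qquad\CL f=Lf+\kappa e(f)\nabla\cdot(w\mu),
\]
where $\nu f=Q^-(\mu,f)$ and $\nu\sim\lag w\rag^\gamma$. We use the following classical facts \cite{CIP}. On $L^2(\mu^{-1})$ the operator $\CK$ is compact, and $L$ is self-adjoint and nonpositive, with a spectral gap and kernel spanned by $\mu$, $w\mu$, $|w|^2\mu$. Since $\nabla\cdot(w\mu)=(3-|w|^2)\mu$, the operator $\CL$ is also self-adjoint, and
\begin{equation}\label{gap}
-\lag\CL f,f\rag_\mu\ge\lambda|f-\FP f|_\mu^2 .
\end{equation}

\subsection{The linear problem}
Let $\ell_0$ be as in Lemma \ref{col}. Put $Y^n_\pm=H^n_{\ell_0+n\pm\gamma/2}$ and $\mathcal V_{a,b}g=aw_2\pa_1g+b\nabla\cdot(wg)$. Then $\mathcal V_{a,b}$ maps $Y^{n+1}_+$ to $Y^n_+$. By Lemma \ref{col}(a) and the rule $\pa_iQ(f,g)=Q(\pa_if,g)+Q(f,\pa_ig)$, the operator $Q$ maps $Y^n_+\times Y^n_+$ to $Y^n_-$.

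\begin{lemma}\label{lin}
Let $n\ge0$ and let $|a|+|b|$ be small, depending on $n$. For $S\in Y^n_-$ with $\FP S=0$ there is a unique $g\in Y^n_+$ with $\FP g=0$ and $(\CL+\mathcal V_{a,b})g=S$. It satisfies $|g|_{Y^n_+}\le C_n|S|_{Y^n_-}$.
\end{lemma}

\begin{proof}
Let $\ell=\ell_0+n$. With the functions $\phi_i$ of Lemma \ref{col}(c), define
\begin{equation}\label{AB}
\mathcal Ag=\sum_i\lag g,\phi_i\rag\lag w\rag^{-2\ell}\phi_i,\qquad\mathcal B=L-\mathcal A,\qquad\text{so that}\quad-\lag\mathcal Bg,g\rag_\ell\ge\lambda|g|^2_{\ell+\gamma/2}.
\end{equation}
The commutators of $\pa_w^\zeta$ with $\mathcal B$ and with $\nu$ involve only derivatives of order less than $|\zeta|$. Hence, for small $\vartheta$, the quadratic forms of $-\mathcal B$ and $\nu$ in the inner product $\sum_{|\zeta|\le n}\vartheta^{|\zeta|}\lag\pa^\zeta_wg,\pa_w^\zeta h\rag_\ell$ control $|g|^2_{Y^n_+}$. The form of $\mathcal V_{a,b}$ is $O(|a|+|b|)|g|^2_{H^n_\ell}$, by integration by parts and Friedrichs' lemma.

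Thus the operators $(1-j)\nu-j\mathcal B-\mathcal V_{a,b}$, $0\le j\le1$, obey a uniform a priori estimate. For $j=0$ the equation is solved along characteristics. By the continuity method, $\mathcal B+\mathcal V_{a,b}$ has an inverse $\mathcal R_{a,b}:Y^n_-\to Y^n_+$, bounded uniformly in $a,b$. For $g\in C_c^\infty$ we have $\mathcal R_{a,b}\mathcal Bg-g=-\mathcal R_{a,b}\mathcal V_{a,b}g$. By density, $\mathcal R_{a,b}\to\mathcal R_{0,0}$ strongly as $a,b\to0$.

Write $\CL-\FP=\mathcal B+\mathcal A'$, where $\mathcal A'$ has finite rank. Then $\CL-\FP:Y^n_+\to Y^n_-$ is Fredholm of index zero. For $n=0$ its range contains $C_c^\infty$ by \eqref{gap}, so it is bijective. It is therefore injective, hence bijective, for every $n$. Since $\mathcal A'$ has finite rank, $I+\mathcal R_{a,b}\mathcal A'$ converges in norm to the invertible operator $I+\mathcal R_{0,0}\mathcal A'$. So $\CL-\FP+\mathcal V_{a,b}$ has a uniformly bounded inverse. Finally, if $(\CL-\FP+\mathcal V_{a,b})g=S$ and $\FP S=0$, integration against $1$ and $w$ gives $\FP g=0$.
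\end{proof}

\subsection{The shear states}
\begin{proof}[Proof of Theorem \ref{th1}]
Nonnegativity is proved at the end of Section \ref{s3} and is not used before that.

\noindent{\it Step 1. Existence and smoothness.} For $G_a=\mu+h$ with $\FP h=0$, problem \eqref{st} becomes
\[
h=-(\CL+\mathcal V_{a,\kappa e(h)})^{-1}\{Q(h,h)+aw_2\pa_1\mu\}.
\]
Fix a large $n$. By Lemma \ref{lin}, for small $a$ the right side preserves a ball of radius $C|a|$ in $Y^n_+$. It is a contraction of this ball for the norm of $Y^0_+$, in which the ball is complete. This gives $G_a$.

The linearized operator on $\ker\FP$ is
\[
\mathcal M_ag=(\CL+\mathcal V_{a,\beta_a})g+Q(h,g)+Q(g,h)+\kappa e(g)\nabla\cdot(wh).
\]
By a Neumann series, $\mathcal M_a^{-1}:Y^j_-\to Y^j_+$ is uniformly bounded on $\ker\FP$ for $j<n$. The difference $d=G_{a'}-G_a$ solves
\[
\mathcal M_ad=-(a'-a)w_2\pa_1G_{a'}-Q(d,d)-\kappa e(d)\nabla\cdot(wd).
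\]
With $a'=a$, this identity gives uniqueness in a small ball of $Y^1_+$. In general it shows that $G_a$ is Lipschitz in $Y^{n-1}_+$ and differentiable in $Y^{n-2}_+$, with $\pa_aG_a=-\mathcal M_a^{-1}(w_2\pa_1G_a)$. By the identity $\mathcal M_{a'}^{-1}-\mathcal M_a^{-1}=\mathcal M_{a'}^{-1}(\mathcal M_a-\mathcal M_{a'})\mathcal M_a^{-1}$, each further derivative of $G_a$ or $\mathcal M_a^{-1}$ costs finitely many units of the index. Taking $n$ large gives the stated regularity.

By uniqueness, $G_a$ is even in $w$ and in $w_3$, and $G_{-a}(w)=G_a(-w_1,w_2,w_3)$. Hence $P_{13}=P_{23}=0$, $\Sigma$ is odd and the $P_{ii}$ are even.

\noindent{\it Step 2. The stress.} Write $G_a=\mu+ag_1+a^2g_2+\cdots$. Then $g_1=\CL^{-1}(w_1w_2\mu)$, and $\eta=-\lag g_1,w_1w_2\rag>0$ by \eqref{gap}. Next,
\[
-\CL g_2=Q(g_1,g_1)+\tfrac12(w_2\pa_1+w_1\pa_2)g_1+\tfrac12\Omega g_1,\qquad\Omega=w_2\pa_1-w_1\pa_2 .
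\]
The first two terms are symmetric under $w_1\leftrightarrow w_2$ and do not contribute to $P_{11}-P_{22}$. Since $\CL$ commutes with rotations, $\Omega g_1=-\CL^{-1}\psi$ with $\psi=(w_1^2-w_2^2)\mu$. Hence $\Psi=\frac12|\CL^{-1}\psi|_\mu^2>0$. On $w_1w_2\mu$ and $\psi$ the operators $\CL^{-1}$ and $L^{-1}$ agree, so $\eta$ and $\Psi$ do not depend on $\kappa$.

The energy balance in \eqref{st} is $3\beta_aT_a=-aP_{12}$. Thus $T_a=1+\eta a^2/(3\kappa)+O(a^4)$. The function $\hat G=T_a^{3/2}G_a(\sqrt{T_a}\,\cdot)$ has unit temperature, and with $\hat a=aT_a^{-\gamma/2}$ it solves
\[
Q(\hat G,\hat G)+\hat aw_2\pa_1\hat G-\tfrac13\hat a\lag\hat G,w_1w_2\rag\nabla\cdot(w\hat G)=0 .
\]
By Lemma \ref{lin}, $L$ is injective on functions with zero mass, momentum and energy. So this equation, which does not contain $\kappa$, determines the Taylor coefficients of $\hat G$ in $\hat a$ recursively. Therefore $\Sigma=\eta\hat a+\eta_3\hat a^3+O(\hat a^5)$ with $\eta_3$ independent of $\kappa$, and \eqref{expn} follows.

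If $\gamma=0$, then $\int w\otimes w\,Q(G_a,G_a)\,dw=\nu_0(T_aI-P)$. The second moments of \eqref{st} give $(\nu_0+2\beta_a)P_{22}=\nu_0T_a$ and $(\nu_0+2\beta_a)\Sigma=a$. With the energy balance this yields $\beta_a=\nu_0\Sigma^2/3$, and then \eqref{cubic}.
\end{proof}

\subsection{The limit equation and the corrector}
From now on we take $N=k+20$. The shear rate solves $\pa_ta=p(t)\pa_x^2\Sigma(a)$ and has constant mean $\bar a$. After the change of time $dt'=p\,dt$, this is a uniformly parabolic quasilinear equation for small $a$, so it has a unique local solution. Since $\Sigma(a)=\eta a+O(a^3)$ and $H^8(\T)$ is an algebra,
\[
\frac d{dt}\|a-\bar a\|^2_{H^8}+\eta\|\pa_xa\|_{H^8}^2\le C\|a\|_{H^8}\|\pa_xa\|^2_{H^8}.
\]
For small $\delta$ the solution is therefore global, and $\|a-\bar a\|_{H^8}\le C\delta e^{-\lambda_0t}$ for some $\lambda_0>0$. Using \eqref{lim} and \eqref{rV} for the time derivatives, we get
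\begin{equation}\label{slow}
\begin{aligned}
&|a|+|\varrho-1|+|p-1|\le C\delta,\\
&\|(a_x,a_t,a_{xt},\varrho_x,\varrho_t,p_t,U_t,V,V_t)\|_{C^3(\T)}\le C\delta e^{-\lambda_0t}.
\end{aligned}
\end{equation}

Define
\[
J_a=\theta\,\mathcal M_a^{-1}\{w_2\pa_a(G_a/\theta)-\Sigma'(a)\pa_1G_a\}.
\]
The expression in braces has zero mass. Its momentum is $(\pa_a(P_{12}/\theta)+\Sigma',\,\pa_a(P_{22}/\theta),\,0)=0$. So $J_a$ is well defined, and it has the regularity of $G_a$ after decreasing $a_*$. It is odd in $w$, so its second moments vanish. Put
\begin{equation}\label{corr}
g=a_xJ_a,\qquad\Gamma=G_a+\eps g.\qquad\text{Then}\quad\varrho\,\mathcal M_ag=w_2\pa_x(\varrho G_a)-U_t\pa_1G_a
\end{equation}
by \eqref{lim} and \eqref{rV}. The function $\Gamma$ has unit mass, zero mean and second moments $P(a)$.

\section{Unsteady problem}\label{s3}

\subsection{Reformulation}
We use the kinetic variables $s=t/\eps^2$ and $m=x/\eps\in\R/\eps^{-1}\mathbb Z$. Spatial norms are now taken with respect to $dm$. The embedding $H^1\subset L^\infty$ is uniform in $\eps\le1$. Let
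\[
\|h\|_\CX^2=\sum_{|\alpha|\le2}\|\pa_m^{\alpha_0}\pa_1^{\alpha_1}\pa_2^{\alpha_2}\pa_3^{\alpha_3}h\|^2_{k_\alpha}=\eps^{-1}\tn{h}^2,
\]
and let $\|h\|_{\CX_\gamma}$ be the same norm with $k_\alpha+\gamma/2$ in place of $k_\alpha$. We set $\ell=k-5$ and assume $\ell\ge\max(\ell_0,6)$.

In this section $u$ denotes the mean velocity of $H$, and $c=w-u$, $\tau=1/\rho$. Define
\[
\CS_0=\pa_s+\rho c_2\pa_m,\qquad\mathsf E=(\eps U_t+a\rho c_2)e_1+\beta c,\qquad\CS=\CS_0-\mathsf E\cdot\nabla_w .
\]
By the chain rule, \eqref{BE} is equivalent to
\begin{equation}\label{eqH}
\CS H=Q(H,H)+3\beta H .
\end{equation}
Its moments are
\begin{equation}\label{mom}
\begin{gathered}
\tau_s=u_{2,m},\qquad u_s+\eps U_te_1+\pa_m(\mathsf Pe_2)=0,\\
3(\rho T)_s=-\rho\lag H_m,c_2|c|^2\rag-2a\rho\mathsf P_{12}-6\beta\rho T .
\end{gathered}
\end{equation}

We decompose the solution as
\[
H=\Phi+f,\qquad\Phi=\rho\,\Gamma(t,x,c).
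\]
Then $\FP f=0$ and $\beta=\rho\beta_a+\kappa e(f)$. The macroscopic errors are
\[
\sigma=\log(\rho/\varrho),\qquad\tilde u=u-\eps Ve_2,\qquad W=(\sigma,\tilde u),\qquad\tilde\tau=\tau-1/\varrho .
\]
With $\mathbf n=(-\Sigma(a),1,0)$ and $\Pi=\lag f,w_2w\rag$, we have $\mathsf Pe_2=pe^\sigma\mathbf n+\Pi$. So \eqref{mom}, \eqref{lim} and \eqref{rV} give
\begin{equation}\label{macro}
\tilde\tau_s=\tilde u_{2,m},\qquad\tilde u_s+\pa_m\{p(e^\sigma-1)\mathbf n+\Pi\}=-\eps^3V_te_2 .
\end{equation}
By \eqref{LEc}, \eqref{data} and \eqref{macro}, the functions $\tilde\tau$ and $\tilde u$ have zero mean. Hence each component of $W$ vanishes somewhere, and
\begin{equation}\label{poin}
\eps\|W\|+\eps^{1/2}\|W\|_{L^\infty}\le C\|W_m\| .
\end{equation}

Inserting $H=\Phi+f$ in \eqref{eqH}, we obtain
\begin{equation}\label{eqf}
\CS f=\CL f+\mathcal N-Y,\qquad Y=\CS_0\Phi-Z,
\end{equation}
where
\begin{align*}
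\mathcal N&=Q(\Phi-\mu,f)+Q(f,\Phi-\mu)+Q(f,f)+3\beta f+\kappa e(f)\nabla\cdot(c\Phi-w\mu),\\
Z&=\eps\rho U_t\pa_1\Gamma+\eps\rho^2\{\mathcal M_ag+\eps Q(g,g)\}.
\end{align*}
Here and below, $\Gamma$, $g$, $\mathcal M_ag$ and $Q(g,g)$ are evaluated at the velocity $c$. We compute $\CS_0\Phi$ by the chain rule and eliminate $\rho_s$ and $u_s$ by \eqref{mom}. The terms of order $\eps$ cancel by \eqref{corr}, and we are left with
\begin{align}
Y&=\rho^2\{\sigma_m(c_2\Gamma+\theta\mathbf n\cdot\nabla\Gamma)-\tilde u_{2,m}\Gamma-c_2\tilde u_m\cdot\nabla\Gamma\}+\rho\,\Pi_m\cdot\nabla\Gamma+\eps^2Y_0,\label{Y}\\
Y_0&=\rho^2\{\varrho^{-1}[c_2\pa_x(\varrho g)-U_t\pa_1g]-Q(g,g)-V_x\pa_2(c_2\Gamma)\}+\rho\Gamma_t .\notag
\end{align}
In $Y_0$ the derivatives in $t$ and $x$ are taken at fixed $c$. Note that $W$ enters $Y-\eps^2Y_0$ only in terms carrying a factor $W_m$ or $\Pi_m$.

The energy, the dissipation and the size of the residual are
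\[
\CE=\|W\|^2_{H^2}+\|f\|_\CX^2,\qquad\CD=\|W_m\|^2_{H^1}+\|f\|^2_{\CX_\gamma},\qquad r=\delta\eps^{3/2}e^{-\lambda_0t}.
\]
By \eqref{slow}, $\eps^2Y_0$ and its derivatives up to order two are $O(r)$ in $\|\cdot\|_{k+1}$, as long as $\CE$ is small. In that range $\CE^{1/2}$ is comparable to $\|H-\varrho\,\Gamma(w-\eps Ve_2)\|_\CX$. Hence each of $\CE^{1/2}$ and $\|H-\varrho G_a\|_\CX$ is bounded by $C$ times the other, plus $C\delta\eps^{1/2}e^{-\lambda_0t}$. In particular $\CE(0)\le C\delta^2\eps$. We shall prove
\begin{equation}\label{goal}
\CE(s)\le C\delta^2\eps\,e^{-\lambda\eps^2s}
\end{equation}
under the a priori assumption
\begin{equation}\label{ap}
\CE\le\delta\eps .
\end{equation}

We write $\varphi\in\CO_j$ if $\varphi$ has norm at most $C\sqrt\delta$ in $W^{j,\infty}_m+H^j_m$. The same notation is used for functions with values in $H^3_{k+2}$. Under \eqref{ap}, the functions $\rho-1$, $u$, $\beta$, $a$, $\eps U_t$ and $\Phi-\mu$ belong to $\CO_2$. By \eqref{mom}, $\beta_s\in\CO_1$.

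\subsection{Vector fields and local existence}
Let $D=\rho\pa_m$. The first equation in \eqref{mom} gives $[D,\CS_0]=0$ and $\tau\CS_0h=\pa_s(\tau h)+\pa_m(c_2h)$. Also $|\nabla_w\cdot(\lag w\rag^{2j}\mathsf E)|\le C\sqrt\delta\lag w\rag^{2j}$. So for $j\le k$,
\begin{equation}\label{en}
\Big|\frac12\frac d{ds}\int\tau|h|_j^2\,dm-\int\tau\lag\CS h,h\rag_j\,dm\Big|\le C\sqrt\delta\,\|h\|_j^2 .
\end{equation}
The coefficients of $\CS$ are Lipschitz in $m$ and affine in $w$. Thus \eqref{en} holds whenever $\|h\|_{j+\gamma/2}$ and $\|\CS h\|_{j-\gamma/2}$ are square integrable in time, by Friedrichs' lemma and a cutoff in $w$.

Define
\[
X_0=D-\beta\pa_2,\qquad X_i=\pa_i\quad(i=1,2,3),\qquad X^\alpha=X_0^{\alpha_0}X_1^{\alpha_1}X_2^{\alpha_2}X_3^{\alpha_3}.
\]
These fields commute with each other and obey the Leibniz rule for $Q$. The derivatives $\pa_m$ and $\pa_2$ cost the same weight in $k_\alpha$. Hence replacing ordinary derivatives by $X^\alpha$ in $\CX$ or $\CX_\gamma$ gives equivalent norms. A direct computation gives
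\begin{equation}\label{com}
\begin{gathered}
{}[X_1,\CS]=-\beta X_1,\qquad[X_3,\CS]=-\beta X_3,\qquad[X_2,\CS]=X_0-a\rho X_1,\\
[X_0,\CS]=-\beta X_0+(\beta_s+\beta Du_2)X_2+(a\rho\beta-D\mathsf E_1)X_1-(D\mathsf E_3)X_3 .
\end{gathered}
\end{equation}
The purpose of $X_0$ is that the term $-(D\beta)c_2\pa_2$ of $[D,\CS]$ has cancelled.

Apart from the term $X_0$ in $[X_2,\CS]$, all coefficients in \eqref{com} are affine in $w$ with coefficients in $\CO_1$. They depend on $w$ only when $X_0$ is replaced by $X_1$ or $X_3$, and this replacement raises $k_\alpha$ by one. In a second order commutator, $X_0$ may fall on a coefficient, which is then in $\CO_0$. The remaining first derivative is then taken in $L^2_m\cap L^\infty_m$, and this costs the same two weights as $X_0$. Therefore, for $|\alpha|\le2$,
\begin{equation}\label{com2}
\big\|[X^\alpha,\CS]h-\alpha_2X^{\alpha+(1,0,-1,0)}h\big\|_{k_\alpha}\le C\sqrt\delta\,\|h\|_\CX .
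\end{equation}

We also have
\begin{equation}\label{QX}
\|X^\alpha Q(h,h)\|_{k_\alpha-\gamma/2}\le C\|h\|_\CX\|h\|_{\CX_\gamma}.
\end{equation}
Indeed, Lemma \ref{col}(a) leads to products $|X^{\alpha'}h|_{k_\alpha+\gamma/2}|X^{\alpha''}h|_3$ with $\alpha'+\alpha''=\alpha$. If $|\alpha''|\le1$, we put the second factor in $L^\infty_m$. Otherwise $\alpha'=0$ and $k_\alpha\le k-2$, and we put the first factor in $L^\infty_m$. The same argument applies when one entry of $Q$ is in $\CO_2$. Under \eqref{ap} we thus get
\begin{equation}\label{N}
\|X^\alpha\mathcal N\|_{k_\alpha-\gamma/2}\le C\sqrt\delta\,\CD^{1/2},\qquad|\alpha|\le2 .
\end{equation}

\begin{lemma}[Local existence]\label{loc}
Let $k$ be large and $\delta$ small. There is $\delta_1>0$, independent of $\eps$ and $\delta$, such that if $\|H-\varrho G_a\|_\CX\le\delta_1$ at a time $s_0$, then \eqref{eqH} has a solution in $C([s_0,s_0+s_*];\CX)\cap L^2(s_0,s_0+s_*;\CX_\gamma)$. The length $s_*>0$ does not depend on $s_0$. The solution is unique among those continuous in $\CX$, and nonnegativity is preserved.
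\end{lemma}

\begin{proof}
Start from $H^0=\varrho G_a$. Given $H^n$, form $\CS^n$ and $\beta^n$ with its moments, and solve along characteristics
\[
\CS^nH^{n+1}+\nu(H^{n+1}-\mu)=\CK(H^n-\mu)+Q(H^n-\mu,H^n-\mu)+3\beta^nH^n
\]
with the given datum. Suppose that $d^n=H^n-\varrho G_a$ is small in $\CX$. The equation for $H^n$ bounds $\pa_s\rho^n$ and $\pa_s\beta^n$ in $H^1_m$. The iterates need not satisfy the continuity equation. This adds to \eqref{en} and \eqref{com} terms whose coefficients are bounded in $H^1_m$ and independent of $w$, so no weight is lost. By \eqref{en}, \eqref{com2}, \eqref{QX} and Lemma \ref{col}(b), for large $k$ and in equivalent norms,
\[
\frac d{ds}\|d^{n+1}\|_\CX^2+\lambda\|d^{n+1}\|^2_{\CX_\gamma}\le\frac\lambda2\|d^n\|^2_{\CX_\gamma}+C_\eps(1+\|d^{n+1}\|_\CX^2).
\]
So the iterates stay small on a short interval.

In the equation for $H^{n+1}-H^n$, the new term $(\CS^n-\CS^{n-1})H^n$ is bounded in $\|\cdot\|_\ell$ by $C\|H^n-H^{n-1}\|_\ell$. The reason is that the first derivatives of $H^n$ lie in $L^\infty_mH^0_{k-4}$. The same energy estimate without derivatives, at weight $\ell$, then gives convergence on a short interval, and also uniqueness. Continuity in $\CX$ follows from \eqref{en}.

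The negative part $H_-$ satisfies
\[
\CS H_-\le Q^+(|H|,H_-)+Q^+(H_-,|H|)-Q^-(H,H_-)+3\beta H_- .
\]
Since $|H|\le\mu+|H-\mu|$ and $\sup_m|H-\mu|_{\ell+1}$ is small, \eqref{en} and Lemma \ref{col}(a),(b) give $\frac d{ds}\int\tau|H_-|_\ell^2\,dm\le C\|H_-\|_\ell^2$. Hence $H_-$ stays zero if it vanishes initially.
\end{proof}

\subsection{The a priori estimate}
\begin{proof}[Proof of Theorem \ref{th2}]
We assume \eqref{ap} and prove \eqref{goal}.

\medskip
\noindent{\it Step 1. Derivatives, modulo finitely many moments.} Let $\mathfrak F$ consist of the functions $w_iw_j$, the functions $\phi_i$ of Lemma \ref{col}(c) for the weights $k-4,\dots,k$, and all their derivatives up to order two. Put
\[
\mathfrak M^2=\|W_m\|^2_{H^1}+\sum_{\phi\in\mathfrak F}\|\lag f,\phi\rag\|^2_{H^2}.
\]
We construct a functional $\CE_1$ such that
\begin{equation}\label{S1}
\frac d{ds}\CE_1+\lambda\CD\le C(\mathfrak M^2+r^2),\qquad\lambda\CE-Cr^2\le\CE_1+\|W\|^2\le C(\CE+r^2).
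\end{equation}

Apply $X^\alpha$ to \eqref{eqf}. By Lemma \ref{col}(a),
\[
\|X^\alpha\CL f-LX^\alpha f\|_{k_\alpha-\gamma/2}\le C\sum_{|\alpha'|<|\alpha|}\|X^{\alpha'}f\|_{k_{\alpha'}+\gamma/2}+C\mathfrak M .
\]
If $\alpha_0\le1$, then \eqref{Y} gives $\|X^\alpha Y\|_k\le C(\mathfrak M+r)$, and we set $h_\alpha=X^\alpha f$.

If $\alpha_0=2$, the term $X_0^2Y$ contains three derivatives of $W$. In this case we set
\[
h_\alpha=X_0^2f+\Theta,\qquad\Theta=D^2\Phi .
\]
Both $\Phi$ and $Z$ are smooth functions of $(t,x,W)$, and their $x$-derivatives are $O(\delta e^{-\lambda_0t})$. Hence
\begin{equation}\label{Th}
\|\Theta\|_{k+2}+\|\nabla_w\Theta\|_{k+1}+\|D^2Z\|_k\le C(\|W_m\|_{H^1}+r).
\end{equation}
Since $D$ commutes with $\CS_0$, we have $\CS\Theta=D^2Y+D^2Z-\mathsf E\cdot\nabla_w\Theta$. Moreover $X_0^2-D^2=-2\beta D\pa_2-(D\beta)\pa_2+\beta^2\pa_2^2$ contains at most one derivative in $m$. So the third derivatives cancel, and
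\[
\|\CS\Theta-X_0^2Y-L\Theta\|_k\le C(\mathfrak M+r).
\]

Write $\alpha'\prec\alpha$ if $|\alpha'|<|\alpha|$, or if $|\alpha'|=|\alpha|$ and $\alpha_2'<\alpha_2$. By the above, \eqref{com2} and \eqref{N}, for all $|\alpha|\le2$,
\[
\|\CS h_\alpha-Lh_\alpha\|_{k_\alpha-\gamma/2}\le C\sum_{\alpha'\prec\alpha}\|X^{\alpha'}f\|_{k_{\alpha'}+\gamma/2}+C(\mathfrak M+r+\sqrt\delta\,\CD^{1/2}).
\]
Integration by parts in $w$ shows that $\|\lag h_\alpha,\phi_i\rag\|\le C(\mathfrak M+r)$. So \eqref{en}, Lemma \ref{col}(c) and \eqref{Th} give
\[
\frac d{ds}\int\tau|h_\alpha|^2_{k_\alpha}dm+\lambda\|X^\alpha f\|^2_{k_\alpha+\gamma/2}\le C\sum_{\alpha'\prec\alpha}\|X^{\alpha'}f\|^2_{k_{\alpha'}+\gamma/2}+C(\mathfrak M^2+r^2+\sqrt\delta\,\CD).
\]
Let $\CE_1$ be a combination of the integrals $\int\tau|h_\alpha|^2_{k_\alpha}dm$ with positive coefficients decreasing fast enough along $\prec$. Since $\|W_m\|_{H^1}\le\mathfrak M$, the first inequality in \eqref{S1} holds for small $\delta$.

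For the second, let $\alpha_0=2$. As $\FP X_0^2f=0$, the mass and momentum of $h_\alpha$ are $D^2\rho$ and $D^2(\rho u)$. Hence $\|W_{mm}\|\le C(\|h_\alpha\|_{k_\alpha}+\sqrt\delta\|W_m\|+r)$. By interpolation, $\|W\|^2_{H^2}\le C(\CE_1+\|W\|^2+r^2)$. Then \eqref{Th} bounds $X_0^2f=h_\alpha-\Theta$, which gives the lower bound. The upper bound follows from \eqref{Th}.

\medskip
\noindent{\it Step 2. The moments.} We now freeze the coefficients. Those in \eqref{Y} differ by elements of $\CO_2$ from their values at $\rho=1$, $u=0$, $\Gamma=\mu$, $\theta\mathbf n=e_2$. With $\psi_i=(w_iw_2-\delta_{i2})\mu$, equation \eqref{eqf} becomes
\begin{equation}\label{fz}
f_s+w_2f_m-\CL f=-\sum_i\tilde u_{i,m}\psi_i+\Pi_m\cdot w\mu+R_2 .
\end{equation}
Here $R_2$ consists of $\mathcal N$, of $\mathsf E\cdot\nabla_wf-(\rho c_2-w_2)f_m$, of $-\eps^2Y_0$, and of products of $W_m$ or $\Pi_m$ with elements of $\CO_2$. Likewise \eqref{macro} gives
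\[
\sigma_s+\tilde u_{2,m}=R_0,\qquad\tilde u_s+\sigma_me_2+\Pi_m=R_1,
\]
where $R_0=(1-\rho)\tilde u_{2,m}-\eps^2(\rho-\varrho)V_x$ and $R_1=-\pa_m\{p(e^\sigma-1)\mathbf n-\sigma e_2\}-\eps^3V_te_2$. Undifferentiated factors $W$ occur with a factor $\eps\delta$, so \eqref{poin} applies to them. Since $\ell=k-5$, we obtain
\begin{equation}\label{R}
\|(R_0,R_1)\|_{H^1}+\|R_2\|_\ell+\|\pa_mR_2\|_\ell\le C(\sqrt\delta\,\CD^{1/2}+r).
\end{equation}

The function $\tilde f=f+(\sigma+\tilde u\cdot w)\mu$ has mass $\sigma$ and momentum $\tilde u$, and it solves
\[
\tilde f_s+w_2\tilde f_m=\CL f+R_2+(R_0+R_1\cdot w)\mu .
\]
Since $\mathfrak F$ contains $1$ and the $w_i$, we have $\mathfrak M^2\le C\sum_{\phi\in\mathfrak F}\|\lag\tilde f_m,\phi\rag\|^2_{H^1}+C\|f\|_\ell^2$. Apply Lemma \ref{comp} to $\tilde f$ and to $\tilde f_m$, for each $\phi\in\mathfrak F$. Use \eqref{R} and $\|f_m\|_\ell^2\le\|f\|_\ell\CD^{1/2}$. For every $\vartheta>0$ we get a functional $I$ with
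\[
\frac d{ds}I+\mathfrak M^2\le\vartheta\CD+C_\vartheta(\|f\|_\ell^2+\delta\CD+r^2),\qquad|I|\le C_\vartheta\CE^{3/4}(\|W\|+\|f\|_\ell)^{1/2}.
\]
The last bound is an interpolation inequality. Fix $\vartheta$ small and let $\CE_2=\CE_1+CI$. For small $\delta$, \eqref{S1} gives
\begin{equation}\label{S2}
\begin{gathered}
\frac d{ds}\CE_2+\lambda_2\CD\le C_2(\|f\|_\ell^2+r^2),\\
\lambda_2\CE-C_2(\|W\|^2+\|f\|_\ell^2+r^2)\le\CE_2\le C_2(\CE+r^2).
\end{gathered}
\end{equation}

\medskip
\noindent{\it Step 3. The acoustic energy.} At order zero, the coefficients of \eqref{macro} cannot be frozen. Put $q=-p\varrho\tilde\tau$. Then $p(e^\sigma-1)=q+O(\sigma^2)$, and \eqref{macro} reads
\begin{equation}\label{ac}
\tilde\tau_s=\tilde u_{2,m},\qquad\tilde u_s+\pa_m(q\mathbf n+\tilde\Pi)=-\eps^3V_te_2 .
\end{equation}
By \eqref{ap} and \eqref{poin},
\[
\|\tilde\Pi-\Pi\|\le C\|\sigma\|\,\|\sigma\|_{L^\infty}\le C(\delta\eps)^{1/2}\eps^{-1/2}\|\sigma_m\|\le C\sqrt\delta\,\CD^{1/2}.
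\]
This is where the factor $\eps$ in \eqref{ap} is needed.

Let $\xi$ be the periodic function with $\xi_m=\tilde u_2$ and $\int\varrho^{-1}\xi\,dm=0$. It vanishes somewhere, so $\eps\|\xi\|\le\|\tilde u_2\|$ and $\eps^2\|\xi\|\le C\CD^{1/2}$. By \eqref{ac},
\[
\xi_s+q=-\tilde\Pi_2-\eps^2\pa_x^{-1}V_t+b(s),
\]
where $\pa_x^{-1}$ is the primitive with zero mean and $b$ does not depend on $m$. To estimate $b$, multiply by $\varrho^{-1}$ and integrate. The normalization of $\xi$ was chosen so that
\[
\int\varrho^{-1}q\,dm=-p\int\tilde\tau\,dm=0,\qquad\int\varrho^{-1}\xi_s\,dm=-\eps^2\int(\varrho^{-1})_t\,\xi\,dm .
\]
Hence $\|b\|\le C(\|\tilde\Pi\|+\eps^2\|\xi\|+r)$, and
\begin{equation}\label{xi}
\|\xi_s+q\|\le C(\CD^{1/2}+r).
\end{equation}

Now define $z=\tilde u_1+\pa_m(\Sigma\xi)$, where $\Sigma=\Sigma(a)$. By \eqref{slow} and \eqref{poin},
\[
\|z-\tilde u_1\|\le C\delta\|\tilde u_2\|,\qquad\|z_m-\tilde u_{1,m}\|\le C\delta\CD^{1/2}.
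\]
The first component of \eqref{ac} becomes
\[
z_s+\pa_m\tilde\Pi_1=\pa_m\{\Sigma(\xi_s+q)+\eps^2\Sigma_t\xi\}.
\]
By \eqref{xi}, the expression in braces has norm at most $C\delta(\CD^{1/2}+r)$. The functional
\[
\CE_W=\frac12\int(p\varrho\tilde\tau^2+z^2+\tilde u_2^2+\tilde u_3^2)\,dm
\]
is comparable to $\|W\|^2$. In its derivative the two terms containing $q\tilde u_{2,m}$ cancel. The term $\frac12\eps^2\int(p\varrho)_t\tilde\tau^2\,dm$ is at most $C\delta\CD$, and $\eps^3|\int V_t\tilde u_2\,dm|\le Cr\CD^{1/2}$, both by \eqref{poin}. We conclude that
\begin{equation}\label{S3}
\frac d{ds}\CE_W\le\int\tilde u_m\cdot\Pi\,dm+C\sqrt\delta\,\CD+Cr\CD^{1/2}.
\end{equation}

\medskip
\noindent{\it Step 4. Caflisch's decomposition.} Let $\mathcal B$ be the operator \eqref{AB} for the weight $\ell$. We split $f=f_1+f_2$ in \eqref{fz}, where
\begin{align*}
(\pa_s+w_2\pa_m-\mathcal B)f_1&=R_2,&f_1(0)&=f(0),\\
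(\pa_s+w_2\pa_m-\CL)f_2&=(\CL-\mathcal B)f_1-\sum_i\tilde u_{i,m}\psi_i+\Pi_m\cdot w\mu,&f_2(0)&=0 .
\end{align*}
The finite rank operator $\CL-\mathcal B$ is bounded from $H^0_\ell$ to $L^2(\mu^{-1})$. So $f_2$ can be solved for in the Gaussian space, and $f_1+f_2=f$ by uniqueness for \eqref{fz} at weight $\ell$. From \eqref{AB} and \eqref{R},
\begin{equation}\label{f1}
\frac d{ds}\|f_1\|_\ell^2+\lambda\|f_1\|_\ell^2\le C(\delta\CD+r^2).
\end{equation}
Since $\FP f=0$, we have $\FP f_2=-\FP f_1$ and $\lag\psi_i,f_2\rag_\mu=\Pi_i-\lag\psi_i/\mu,f_1\rag$. Therefore \eqref{gap} gives
\begin{equation}\label{f2}
\frac12\frac d{ds}\|f_2\|^2_\mu+\lambda\|f_2\|_\mu^2\le-\int\tilde u_m\cdot\Pi\,dm+C\|f_1\|_\ell^2+C\|f_1\|_\ell\CD^{1/2}.
\end{equation}
The integrals in \eqref{S3} and \eqref{f2} cancel. Given $\vartheta>0$, set $\CE_3=\CE_W+\frac12\|f_2\|^2_\mu+K_\vartheta\|f_1\|_\ell^2$ with $K_\vartheta\ge1$ large. Then
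\begin{equation}\label{S4}
\begin{gathered}
\frac d{ds}\CE_3+\lambda_3(\|f_1\|_\ell^2+\|f_2\|_\mu^2)\le(\vartheta+C_\vartheta\sqrt\delta)\CD+C_\vartheta r^2,\\
\CE_3\ge\lambda_3(\|W\|^2+\|f\|_\ell^2),
\end{gathered}
\end{equation}
with $\lambda_3>0$ independent of $\vartheta$.

\medskip
\noindent{\it Step 5. Conclusion.} Let $\CE_*=\CE_2+K\CE_3$. We first choose $K$ large in terms of $C_2/\lambda_3$, then $\vartheta=\lambda_2/(4K)$, and finally $\delta_0$ small. By \eqref{S2} and \eqref{S4},
\begin{gather*}
\frac d{ds}\CE_*+\lambda(\CD+\|f_1\|_\ell^2+\|f_2\|_\mu^2)\le Cr^2,\\
\lambda\CE-Cr^2\le\CE_*\le C(\CE+\|f_1\|^2_\ell+\|f_2\|_\mu^2+r^2).
\end{gather*}
By \eqref{poin}, $\eps^2\CE\le C\CD$. Hence, for some $\lambda\in(0,\lambda_0]$,
\[
\frac d{ds}\CE_*+\lambda\eps^2\CE_*\le C\delta^2\eps^3e^{-2\lambda_0\eps^2s}.
\]
Since $\CE_*(0)\le C\delta^2\eps$, this proves \eqref{goal}. For small $\delta_0$, \eqref{goal} improves \eqref{ap}. Lemma \ref{loc} and a continuity argument now give the global solution, its uniqueness, the preservation of nonnegativity, and \eqref{main}.

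To prove \eqref{cons}, recall that norms in $x$ are $\eps^{1/2}$ times norms in $m$. For the velocity $u_1$ of $F$ we have $\eps u_1-U=\eps\tilde u_1$ and $\eps\pa_yu_1/\rho=a+\tilde u_{1,m}$. Also $\mathsf P=\rho P(a)+\lag f,w\otimes w\rag$. So \eqref{cons} follows from \eqref{goal}.

Finally, let $y^\eps(t,x)$ and $y^0(t,x)$ be the positions of the mass point $x$ in the gas and in the fluid, both vanishing at $(0,0)$. Their difference has $x$-derivative $\tilde\tau$ and $t$-derivative $\tilde u_2/\eps$, so its mean is constant in time. Hence $|y^\eps-y^0|\le C\delta\eps$ for all $t$. As $\varrho$ and $U$ are uniformly Lipschitz in $x$, the Eulerian statement follows. This proves Theorem \ref{th2}.
\end{proof}

It remains to prove that $G_a\ge0$. Apply Theorem \ref{th2} with $\eps=1$, $U_0=\bar ax$ and $H_0=\mu$. Then $\varrho=1$, and \eqref{data} holds with $\delta=\delta_0$ when $|\bar a|$ is small. By \eqref{main}, $G_{\bar a}$ is the limit of the nonnegative functions $H(t)$. After decreasing $a_*$, and $\delta_0$ with it, the proof of Theorem \ref{th1} is complete.

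\section{Appendix}\label{s4}

Polynomially weighted estimates of the following kind go back to Carleman and to \cite{AEP}, see also \cite{DL,GMM}. We give a proof of the $L^2$ form that we use.

\begin{lemma}\label{col}
Assume \eqref{ker} and let $\ell\ge4$.
\begin{itemize}
\item[(a)] $|Q^\pm(f,g)|_{\ell-\gamma/2}\le C_\ell\big(|f|_3|g|_{\ell+\gamma/2}+|f|_{\ell+\gamma/2}|g|_3\big)$.
\item[(b)] With $C$ independent of $\ell$,
\[
|Q^+(\mu,g)|_{\ell-\gamma/2}+|Q^+(g,\mu)|_{\ell-\gamma/2}+|\CK g|_{\ell-\gamma/2}\le C\ell^{-1/2}|g|_{\ell+\gamma/2}+C_\ell|g|_3 .
\]
\item[(c)] There is $\ell_0\ge5$ such that for each $\ell\ge\ell_0$ there are finitely many $\phi_i\in C_c^\infty(\R^3)$ with
\[
-\lag Lg,g\rag_\ell\ge\lambda|g|^2_{\ell+\gamma/2}-\sum_i\lag g,\phi_i\rag^2 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{car}
\iint|v-v_*|^\gamma\lag v'\rag^{-6}\lag v_*'\rag^{-6}\,d\omega\,dv_*\le C\lag v\rag^{\gamma-6}.
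\end{equation}
Let $E=|v|^2+|v_*|^2$. For $|v|\le1$ it suffices to note that $\lag v'\rag^2\lag v_*'\rag^2\ge1+E$. Let $|v|\ge1$. We have $|v'|^2=E/2+z$ and $|v_*'|^2=E/2-z$, where $z$ is uniformly distributed on $[-z_0,z_0]$ and $z_0^2=E^2/4-(v\cdot v_*)^2$. Put $\xi=(v\cdot v_*)^2/E$, so that $z_0\le E/2-\xi$ and $\xi\le E/4$.

The function $((1+E/2)^2-z^2)^{-3}$ increases with $|z|$. Its mean over $[0,z_0]$ is thus at most its mean over $[0,E/2-\xi]$, which is at most $CE^{-4}(1+\xi)^{-1}$. Write $v_*=jv/|v|+\zeta$ with $j\in\R$ and $\zeta\perp v$. Then $1+\xi\ge|v|^2(1+j^2)/E$. The left side of \eqref{car} is therefore at most
\[
C|v|^{-2}\int_\R\int_{\R^2}(1+j^2)^{-1}(|v|^2+|\zeta|^2)^{\gamma/2-3}\,d\zeta\,dj\le C|v|^{\gamma-6}.
\]

Since $B_0$ is bounded, the pre-post collisional change of variables gives
\[
|\lag Q^+(f,g),h\rag_\ell|\le C\iiint|v-v_*|^\gamma|f(v_*)g(v)h(v')|\lag v'\rag^{2\ell}\,d\omega\,dv_*\,dv,
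\]
and the right side is symmetric in $f$ and $g$. By the Cauchy--Schwarz inequality and \eqref{car}, it is at most $CJ^{1/2}|h|_{\ell+\gamma/2}$, where $C$ does not depend on $\ell$ and
\[
J=\iiint|v-v_*|^\gamma f(v_*)^2g(v)^2\lag v\rag^6\lag v_*\rag^6\lag v'\rag^{2\ell-6}\,d\omega\,dv_*\,dv .
\]
The bound $|v-v_*|^\gamma\lag v'\rag^{2\ell-6}\le C_\ell(\lag v\rag^{2\ell-6+\gamma}+\lag v_*\rag^{2\ell-6+\gamma})$ gives (a) for $Q^+$. For $Q^-$ we use $|Q^-(f,g)|\le C|f|_3\lag v\rag^\gamma|g|$ pointwise.

If $f=\mu$, then $J=\int g^2\lag v\rag^{2\ell+\gamma}j_\ell(v)\,dv$ with a bounded function $j_\ell$. As $|v|\to\infty$ in a direction $\hat v$, we have $|v'|^2/|v|^2\to(1+\hat v\cdot\omega)/2$. By dominated convergence,
\[
j_\ell(v)\to C\int_{\mathbb S^2}\Big(\frac{1+\hat v\cdot\omega}2\Big)^{\ell-3}d\omega=\frac{4\pi C}{\ell-2},
\]
and the convergence is uniform since $j_\ell$ is radial. This proves (b), because $\CK g=Q^+(\mu,g)+Q^+(g,\mu)-Q^-(g,\mu)$.

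For (c), apply (b) to $g\mathbf 1_{|v|>M}$. If $M$ is large, the operator $g\mapsto\CK(g\mathbf 1_{|v|>M})$ has norm at most $2C\ell^{-1/2}$ from $H^0_{\ell+\gamma/2}$ to $H^0_{\ell-\gamma/2}$. The operator $g\mapsto\CK(g\mathbf 1_{|v|\le M})$ factors through the compact operator $\CK$ on $L^2(\mu^{-1})$. So it is a norm limit of finite rank operators built on functionals $\lag g,\phi_i\rag$ with $\phi_i\in C_c^\infty$. Hence
\[
|\CK g|_{\ell-\gamma/2}\le3C\ell^{-1/2}|g|_{\ell+\gamma/2}+C_\ell\sum_i|\lag g,\phi_i\rag| .
\]
Since $\nu\ge\lambda\lag v\rag^\gamma$, (c) follows for large $\ell$, after rescaling the $\phi_i$.
\end{proof}

The last lemma provides the compensating operator.

\begin{lemma}\label{comp}
Let $\phi$ be smooth with $|\phi|\le C\lag w\rag^2$, and let $\vartheta>0$. There is a bounded operator $\mathsf K$ on $L^2(\R^3)$ with the following property. If $h$ is periodic in $m$, continuous in time with values in $H^1_mH^0_5$, and solves $h_s+w_2h_m=S$ with $S\in L^2_{s,m,w}$, then
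\[
\frac d{ds}\int\lag\mathsf Kh,h_m\rag\,dm+\|\lag h_m,\phi\rag\|^2\le\vartheta\|h_m\|_5^2+C_\vartheta\|S\|^2 .
\]
The operator and the constant do not depend on the period.
\end{lemma}

\begin{proof}
The part of $\phi$ supported in $|w|\ge M$ contributes at most $CM^{-3}\|h_m\|_5^2$. So we may assume that $\phi$ has compact support. For $d>0$, let $\mathsf K$ have the antisymmetric kernel
\[
\mathsf K(w,w')=\phi(w)\phi(w')\frac{w_2'-w_2}{d^2+(w_2-w_2')^2}.
\]
Integration by parts in $m$ gives
\[
\frac d{ds}\int\lag\mathsf Kh,h_m\rag\,dm=2\int\lag\mathsf K(S-w_2h_m),h_m\rag\,dm .
\]
By symmetrization, for any $g\in L^2(\R^3)$,
\[
2\lag\mathsf K(w_2g),g\rag=\lag g,\phi\rag^2-\iint\frac{d^2}{d^2+(w_2-w_2')^2}(\phi g)(w)(\phi g)(w')\,dw\,dw' .
\]
By Young's convolution inequality in $w_2$, the last integral is at most $C_\phi d\,|g|_0^2$. It remains to take $d$ small and to apply the Cauchy--Schwarz inequality to the term containing $S$.
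\end{proof}

\end{document}
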